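# A singly exponential Real Nullstellensatz for free modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Cimprič's Real Nullstellensatz for submodules of $\mathbb R[X_1,\dots,X_d]^n$ with explicit certificates. Their degree is singly exponential in $d$ and, for fixed $d$, polynomial in $n$ and in the degree of the data. The bound is new even for $n=1$, where the best previous bound was a tower of five exponentials. We also obtain a singly exponential bound for Hilbert's 17th problem.

## 1. Introduction

Let $R=\mathbb R[X_1,\dots,X_d]$, $d\ge1$, and let $\Sigma\subset R$ be the set of sums of squares. Elements of $M=R^n$ are rows, and $|f|^2=ff^T$. Let $N\subseteq M$ be generated by the rows of a matrix $G$. Put

$$\sqrt[\mathcal E]{N}=\{f\in M: f(a)v=0\text{ for all }a\in\mathbb R^d,\ v\in\mathbb R^n\text{ with }G(a)v=0\},$$

$$\alpha(N)=\{f\in M: f\otimes f+\textstyle\sum_i s_i\otimes s_i\in M\otimes N+N\otimes M\text{ for some }s_i\in M\}.$$

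### Previous results

Cimprič [C1] proved that $\sqrt[\mathcal E]{N}$ equals the real radical $\bigcup_t\alpha^t(N)$. Equivalently, he proved the one-sided Real Nullstellensatz for matrix polynomials. He later simplified the definition of reality and treated quaternionic matrices [C2], finitely generated modules and coherent sheaves [C3], and modules over PI rings [C4]. These theorems are qualitative: they bound neither $t$ nor the degrees in a certificate.

For $n=1$, the best general degree bound I know is due to Lombardi, Perrucci and Roy [LPR]. For the Real Nullstellensatz, the Positivstellensatz and Hilbert's 17th problem, it is a tower of five exponentials. For the last problem, in degree $D$, it is

$$2^{2^{2^{D^{4^d}}}}.$$

This was still cited as the best bound in 2026 [DS]. Better bounds exist in special cases, such as curves [BSV]. The known lower bounds for the Positivstellensatz are singly exponential [GV].

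### New results

Throughout, $C$ denotes a sufficiently large absolute constant.

**Theorem A.** *Let the entries of $G$ have degree at most $D\ge1$. There is a power of two $q\le(2nD)^{Cd^8}$, depending only on $n,d,D$, such that the following are equivalent for $f\in R^n$.*

1. *$f\in\sqrt[\mathcal E]{N}$.*
2. *There are $f_0=f,\ f_1,\dots,f_{n-1},\ f_n=0$ in $R^n$, and $\sigma_j\in\Sigma$, $h_j\in R$ and polynomial rows $w_j$, all of degree at most $(1+\deg f)(2nD)^{Cd^8}$, such that*
$$(|f_j|^{2q}+\sigma_j)\,f_j=h_jf_{j+1}+w_jG\qquad(0\le j<n).$$

*Moreover, $\sqrt[\mathcal E]{N}=\alpha^t(N)$ for $t=n(2+\log_2q)=O(nd^8\log(2nD))$.*

Theorem A contains the main theorems of [C1]. For left ideals of matrices, apply it row by row. For a quotient $R/(a_1,\dots,a_m)$, append the rows of the matrices $a_iI_n$ to $G$.

The main work is the scalar case. For a list $(a_i)$ and a set $S$ of indices, write $a_S=\prod_{i\in S}a_i$. Write $[s]=\{1,\dots,s\}$.

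**Theorem B.** *Let $F,g_1,\dots,g_m,a_1,\dots,a_s\in R$ have degree at most $D$, where $D\ge2$.*

*(a) If $F\ne0$ is nonnegative on $\mathbb R^d$, then $\sigma_1F=\sigma_0$ for some nonzero $\sigma_0,\sigma_1\in\Sigma$ of degree at most $(2^dD)^{Cd^4}$.*

*(b) If $f\in R$ vanishes at the common real zeros of the $g_i$, then $f^{2p}+\sigma=\sum h_ig_i$ with $\sigma\in\Sigma$, $p\le D^{Cd^8}$, and all degrees at most $(1+\deg f)D^{Cd^8}$.*

*(c) If $f$ vanishes on $\{g_i=0,\ a_j\ge0\text{ for all }i,j\}$, then $f^{2p}+\sum_{S\subseteq[s]}\sigma_Sa_S=\sum h_ig_i$ with $\sigma_S\in\Sigma$. The bounds are those of (b) with $d+s$ in place of $d$.*

Singly exponential growth is unavoidable, by a standard example. Take $n=1$, $f=X_d$ and

$$N=(X_1^D,\ X_2^D-X_1,\ \dots,\ X_d^D-X_{d-1}).$$

Then $R/N=\mathbb R[X_d]/(X_d^{D^d})$. Orders of vanishing force $2q+1\ge D^d$ and $t\ge d\log_2D$. I do not claim that the exponent $d^8$ is optimal.

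### Method and tools

If no certificate of degree $k$ exists, there is a functional that is positive on squares of low degree. It assigns approximate signatures to quadratic forms over a function field (§2). A sign-rank bound makes case distinctions cheap for these signatures (§3), and trace forms still count points (§4). A critical point argument then produces a real point in $d$ steps (§5).

Trace forms and Thom's lemma are also ingredients of [LPR]. We use quantitative versions of Scharlau's transfer and of the fact that isotropic Pfister forms are hyperbolic [S]. Signatures are compared with Hilbert functions in [BSV], and §2 is related to the rank-metric viewpoint of [EG].

We quote three results. The degree of a variety means the sum of the degrees of its complex irreducible components.

* **Forster [F].** Let $E$ be an $a\times b$ matrix with entries $\pm1$ and operator norm $\|E\|$. Every real matrix with strict sign pattern $E$ has rank at least $\sqrt{ab}/\|E\|$.
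* **Heintz [H].** Affine varieties satisfy $\deg(Y\cap Y')\le\deg Y\deg Y'$. A variety $Y$ is the zero set of polynomials of degree at most $\deg Y$. They can be taken real if $Y$ is defined over $\mathbb R$.
* **Kollár [K, Corollary 1.7].** Let $u_i\in R$ have degree at most $\Delta$, where $\Delta\ge3$. If $f\in R$ vanishes at their common complex zeros, then $f^e=\sum h_iu_i$ with $e\le\Delta^d$ and $\deg(h_iu_i)\le(1+\deg f)\Delta^d$.

## 2. Approximate signatures

Let $E\supseteq\mathbb R$ be a field, and let $U\ni1$ be a finite-dimensional real subspace of $E$. A possibly empty list $(f_1,\dots,f_s)$ in $E^\times$ is **consistent on $U$** if there is an $\mathbb R$-linear map $L:E\to\mathbb R$, called a *witness*, with

$$L(f_Su^2)>0\qquad(S\subseteq[s],\ 0\ne u\in U).$$

If there is no witness, then $0$ lies in the convex hull of the compact set $\{f_Su^2:S\subseteq[s],\ \|u\|=1\}$. So there is a nonempty relation

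$$\sum_l f_{S_l}u_l^2=0,\qquad 0\ne u_l\in U.\tag{1}$$

A **point** is a field $K\supseteq\mathbb R$ together with $x\in K^d$. Put

$$A_j=\{p(x):p\in R,\ \deg p\le j\},\qquad A=\bigcup_jA_j,\qquad \nu_j=\dim_{\mathbb R}A_j.$$

Elements of $A_j$, and matrices over $A_j$, are said to have *degree at most $j$*. We say **$k$-consistent** for consistent on $A_k$. Fix a point for §§2–4.

**Lemma 1.** *For $1\le\delta\le k$ we have $\nu_k-\nu_{k-\delta}\le(d\delta/k)\,\nu_k$.*

*Proof.* Fix a graded monomial order. Then $\nu_j$ counts the standard monomials of degree at most $j$ for the kernel of $R\to K$. Homogenize them to a set $\Omega_j\subset\mathbb N^{d+1}$ of exponent vectors with sum $j$. Lowering a positive coordinate of a vector in $\Omega_{j+1}$ by one gives a vector in $\Omega_j$. Hence

$$(j+1)\nu_{j+1}=\sum_{\beta\in\Omega_{j+1}}\sum_i\beta_i\le\sum_{\gamma\in\Omega_j}\sum_i(\gamma_i+1)=(j+d+1)\nu_j.$$

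So $\nu_j/\binom{j+d}{d}$ is nonincreasing, and $\nu_{k-\delta}/\nu_k\ge\prod_{i=1}^d\bigl(1-\frac{\delta}{k+i}\bigr)\ge1-d\delta/k$. ∎

A **form** is a symmetric matrix over $A$ that is invertible over $K$. We write $\langle a,b,\dots\rangle$ for diagonal forms and $\perp$ for block sums. Let $L$ be positive on the nonzero squares of elements of $A_k$. For a form $Q$ of size $n$, define

$$\mu(Q)=\frac1{\nu_k}\operatorname{signature}\bigl(A_k^n\ni u\mapsto L(u^TQu)\bigr).$$

We call $\mu$ a **signature of order $k$**. It is additive under $\perp$, and it satisfies $\mu(-Q)=-\mu(Q)$, $|\mu(Q)|\le n$ and $\mu\langle1\rangle=1$.

**Lemma 2.** *Let $Q$ be a form of size $n$, and let $\delta\ge1$.*

*(a) If $P\in GL_n(K)$ has degree at most $\delta$, then $|\mu(P^TQP)-\mu(Q)|\le2nd\delta/k$.*

*(b) Suppose $Q$ has degree at most $\delta$ and has a totally isotropic $K$-subspace of dimension $n/2$ spanned by vectors of degree at most $\delta$. Then $|\mu(Q)|\le2nd\delta/k$.*

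*Proof.* We may assume $\delta\le k$. Put $W=A_k^n$, $W'=A_{k-\delta}^n$ and $c=\dim W-\dim W'$. By Lemma 1, it suffices to bound the unnormalized quantities by $2c$.

(a) Restriction to a subspace of codimension $c$ changes a real signature by at most $c$. The real form attached to $P^TQP$, restricted to $W'$, is isometric to the one attached to $Q$, restricted to $PW'\subseteq W$.

(b) If $0\ne u\in W'$, then $v=Qu$ lies in $W$ and $L(v^TQu)=L(v^Tv)>0$. So the radical of the real form meets $W'$ trivially, and its dimension $n_0$ is at most $c$.

Choose $n/2$ of the spanning vectors that are independent over $K$. Their combinations with coefficients in $A_{k-\delta}$ form a totally isotropic real subspace of dimension $(\dim W-c)/2$. Thus the inertia indices satisfy $n_\pm\le(\dim W+c)/2$, and

$$\pm(n_+-n_-)=2n_\pm+n_0-\dim W\le2c.\qquad∎$$

### Small data

Fix an integer $H\ge\max(2,d)$. A family of elements of $K$ is **small** if it has at most $H^{O(1)}$ members, each a quotient of elements of degree $H^{O(1)}$. Implied constants in conclusions depend only on those in hypotheses. In the application they are all absolute.

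A small family has a common denominator of degree $H^{O(1)}$. Hence products, determinants, characteristic polynomials and inverses of small matrices are small.

A small form can be diagonalized by a small matrix over $A$. Indeed, a generic real change of basis makes its leading principal minors nonzero. Then use the determinantal Gram–Schmidt formulas and clear denominators.

Given a signature of order $k$, write $a\approx b$ if $|a-b|\le H^{O(d)}/k$. If two small forms are congruent by a small matrix, then their values under $\mu$ are $\approx$ equal. To see this, clear denominators and apply Lemma 2(a) twice.

A **small algebra** is an étale $K$-algebra $B$, that is, a finite product of finite field extensions, with a basis $b_1=1,\dots,b_n$ whose structure constants lie in $A_\delta$, where $n,\delta\le H^{O(1)}$. Put $B_j=\sum_iA_jb_i$, so that $B_iB_j\subseteq B_{i+j+\delta}$. Elements of $B_j$ have *degree at most $j$*. A **small unit** is a unit of degree $H^{O(1)}$. For a small unit $f$, the trace form

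$$T_B(f)=\bigl(\operatorname{Tr}_{B/K}(fb_ib_j)\bigr)_{i,j}$$

is a small form.

For $z\in B_j$ with $j\ge1$, remove all factors $Z$ from its characteristic polynomial. Call the result $\chi(Z)$, and put $z^\circ=\chi(z)$. Since $B$ is étale:

$$zz^\circ=0,\quad z^\circ\ne0\text{ in every field factor in which }z=0,\quad \deg z^\circ\le H^{O(1)}j.\tag{2}$$

## 3. A quadrature formula

Let $f_1,\dots,f_s$ be small units of a small algebra $B$ of dimension $n$, with $s\le H^{O(1)}$. Let $r\ge1$ be an arbitrary integer. For $0\le t\le s$, call $\varepsilon\in\{\pm1\}^t$ **$r$-admissible** if, for some projection $\pi$ of $B$ onto a field factor, the list $(\varepsilon_i\pi f_i)_{i\le t}$ is consistent on $\pi(B_r)$. Let $\mathcal C_t$ be the set of these patterns, and put $\mathcal C=\mathcal C_s$.

**Lemma 3.** *We have $|\mathcal C|\le H^{O(d)}$, independently of $r$. For every signature $\mu$ of order $k$ there are real numbers $w_\varepsilon$ with $|w_\varepsilon|\le n$ such that*

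$$\Bigl|\mu T_B(f_I)-\sum_{\varepsilon\in\mathcal C}w_\varepsilon\varepsilon_I\Bigr|\le H^{O(d)}\frac rk\qquad\text{for all }I\subseteq[s].$$

*Proof.* **Step 1: few patterns are admissible.** For $\varepsilon\in\mathcal C_t$, compose a witness with $\pi$ to get $L_\varepsilon:B\to\mathbb R$. Consider the matrix $(L_\varepsilon(f_S))$, indexed by $\varepsilon\in\mathcal C_t$ and $S\subseteq[t]$.

All $f_S$ lie in one space $B_j$ with $j\le H^{O(1)}$. So the matrix has rank at most $n(j+1)^d\le H^{O(d)}$. Its sign matrix $(\varepsilon_S)$ has orthogonal rows of length $2^{t/2}$, and therefore has norm $2^{t/2}$. By Forster's theorem the rank is at least $|\mathcal C_t|^{1/2}$. Thus $|\mathcal C_t|\le H^{O(d)}$.

**Step 2: inadmissible patterns have little weight.** For $\varepsilon\in\{\pm1\}^t$ put

$$w(\varepsilon,I)=2^{-t}\sum_{S\subseteq[t]}\varepsilon_S\,\mu T_B(f_If_S).$$

We claim that

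$$|w(\varepsilon,I)|\le H^{O(1)}r/k\qquad\text{if }\varepsilon\notin\mathcal C_t.\tag{3}$$

Put $a_i=\varepsilon_if_i$. For each field factor, (1) gives an element $z=\sum_la_{S_l}u_l^2$, with $u_l\in B_r$, such that $z$ vanishes in that factor and the $u_l$ do not. By (2), replacing $u_l$ by $z^\circ u_l$ gives a relation valid in all of $B$ and still nontrivial in that factor. Add these relations over all factors. We obtain

$$\sum_la_{S_l}u_l^2=0\text{ in }B,\qquad\deg u_l\le H^{O(1)}r,$$

where in each field factor some $u_l$ is nonzero.

Let $\widetilde B=B[W_1,\dots,W_t]/(W_i^2-a_i)$, with $B$-basis $(W_S)$. Let $\beta(y,y')$ be the coefficient of $1$ in $yy'$. This bilinear form is diagonal with entries $a_S$.

Choose pairwise anticommuting real symmetric matrices $\gamma_l$ with $\gamma_l^2=1$, of some size $m$. Tensor products of the real Pauli matrices provide them. Give $\widetilde B^m$ the orthogonal sum of $m$ copies of $\beta$, again denoted $\beta$. The operators $\Gamma_l=W_{S_l}\gamma_l$ and $\Gamma=\sum_lu_l\Gamma_l$ are self-adjoint, and

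$$\Gamma^2=0,\qquad\Gamma\Gamma_l+\Gamma_l\Gamma=2u_la_{S_l}.$$

Over each field factor, some $2u_la_{S_l}$ is invertible. Hence $\ker\Gamma=\operatorname{im}\Gamma$. So $\operatorname{im}\Gamma$ is a totally isotropic subspace of half dimension for the $K$-form $\operatorname{Tr}_{B/K}(f_I\beta)$.

This form consists of $m$ copies of $\perp_ST_B(f_Ia_S)$, and has size $m2^tn$. Its entries, and those of the $K$-matrix of $\Gamma$, have degree at most $H^{O(1)}r$. The number of summands in $\Gamma$ is irrelevant, because addition does not raise degrees. Apply Lemma 2(b) and divide by $m2^t$. This proves (3).

**Step 3: summation.** We have $w(\emptyset,I)=\mu T_B(f_I)$ and

$$w(\varepsilon,I)=w((\varepsilon,1),I)+w((\varepsilon,-1),I).$$

Expand along the binary tree, stopping at inadmissible nodes. Prefixes of admissible patterns are admissible. By Step 1, we stop at no more than $1+2\sum_{t<s}|\mathcal C_t|\le H^{O(d)}$ inadmissible nodes. By (3),

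$$\Bigl|\mu T_B(f_I)-\sum_{\varepsilon\in\mathcal C}w(\varepsilon,I)\Bigr|\le H^{O(d)}r/k.$$

Finally, $f_If_S=f_{I\triangle S}f_{I\cap S}^2$, so $\mu T_B(f_If_S)\approx\mu T_B(f_{I\triangle S})$. For $\varepsilon\in\{\pm1\}^s$ this gives $w(\varepsilon,I)\approx\varepsilon_Iw(\varepsilon,\emptyset)$. Take $w_\varepsilon=w(\varepsilon,\emptyset)$. ∎

**Corollary 4.** *Let $a,f_1,\dots,f_s\in A\setminus\{0\}$ have degree $H^{O(1)}$, with $s\le H^{O(1)}$. There is a factor $\Theta\le H^{O(d)}$ with the following property. If $(a)$ is $k$-consistent and $k\ge\Theta r$, then $(a,\varepsilon_1f_1,\dots,\varepsilon_sf_s)$ is $r$-consistent for some signs $\varepsilon_i$.*

*Proof.* The witness gives a signature of order $k$ with $\mu\langle1\rangle+\mu\langle a\rangle=2$. Apply Lemma 3 to $B=K$ and $(a,f_1,\dots,f_s)$. For suitable $\Theta$ it gives $\sum_{\mathcal C}w_\varepsilon(1+\varepsilon_0)\ne0$, where $\varepsilon_0$ is the sign attached to $a$. So some admissible pattern has $\varepsilon_0=1$. ∎

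## 4. Trace forms count points

Over an ordered field, the signature of $T_B(1)\perp T_B(a)$ is twice the number of real points of $B$ at which $a>0$. In particular it is nonnegative. We need an approximate version of this fact.

Say that $\mu$ **orders** a list $(c_i)$ in $A\setminus\{0\}$ if there are signs $\eta_i$ with $\mu\langle c_ic_j\rangle=\eta_i\eta_j$ for all $i,j$.

**Lemma 5.** *Let $p\in A[Z]$ be monic and separable of degree $n$, where $1\le n\le H^{O(1)}$, with coefficients of degree $H^{O(1)}$. Give $B=K[Z]/(p)=K[\theta]$ its power basis, and let $a$ be a small unit of $B$.*

*There is a list $\mathcal F$ of $H^{O(d)}$ nonzero elements of degree $H^{O(1)}$, and a threshold $k_0\le H^{O(d)}$, such that every signature of order $k\ge k_0$ that orders $\mathcal F$ satisfies*

$$\mu T_B(1)+\mu T_B(a)\ge-\tfrac12.$$

*Proof.* For $l\in[n]$ put $z_l=p^{(l)}(\theta)$ and $f_l=z_l+z_l^\circ$. By (2), $f_l$ is a small unit, and it equals $z_l$ in every factor in which $z_l\ne0$.

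Since $p$ is separable, $B\otimes_KB\cong B\times B'$, where

$$B'=B[Z]\big/\bigl(p(Z)/(Z-\theta)\bigr)=K[\theta,\theta'].$$

With the basis $\theta^i\theta'^j$ ($i<n$, $j<n-1$), the algebra $B'$ is small. The matrix of the isomorphism is small too. The element $y=\theta'-\theta$ is a unit of $B'$. If $n=1$, then $B'=0$ and all terms involving it are omitted.

Apply Lemma 3 to $B'$ and the units

$$y,\quad a(\theta),\quad a(\theta'),\quad f_l(\theta),\quad f_l(\theta')\qquad(l\in[n]).$$

Take $r\le H^{O(1)}$ large enough that $1,y,\dots,y^n\in B'_r$. Write a pattern as $\varepsilon=(\kappa,\xi,\xi',\tau,\tau')$, with $\tau,\tau'\in\{\pm1\}^n$.

**Step 1: every admissible pattern has $\tau\ne\tau'$.** This is Thom's lemma. Suppose that $\tau=\tau'$, and let $L$ be a witness in a factor of $B'$. The real polynomial $\psi(t)=L(p(\theta+ty))$ vanishes at $0$ and $1$. For $l\in[n]$, each of

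$$\psi^{(l)}(0)=L(y^lp^{(l)}(\theta)),\qquad\psi^{(l)}(1)=L(y^lp^{(l)}(\theta'))$$

is zero or has sign $\kappa^l\tau_l$. Also, $\psi^{(n)}=n!\,L(y^n)$ is a nonzero constant.

If $l\ge1$ and $\psi^{(l+1)}$ does not change sign on $[0,1]$, then $\psi^{(l)}$ is monotone there. Its endpoint values show that it does not change sign either. By descending induction, $\psi$ is monotone on $[0,1]$. Hence $\psi=0$, a contradiction.

**Step 2: the list $\mathcal F$.** Put $b=1/(8n^2(1+|\mathcal C|))$. There is a multiset $\mathcal S$ of $\lceil2(n+1)/b^2\rceil\le H^{O(d)}$ subsets of $[n]$ such that

$$\Bigl|\frac1{|\mathcal S|}\sum_{S\in\mathcal S}\rho_S\Bigr|\le b\qquad\text{for all }\rho\in\{\pm1\}^n\setminus\{(1,\dots,1)\}.\tag{4}$$

This is a small-bias set in the sense of [NN]. It exists because, by Hoeffding's inequality, independent uniform subsets fail (4) with probability at most $2^{n+1}e^{-(n+1)}<1$.

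For each $S\in\mathcal S$, diagonalize $Q_S=T_B(f_S)\perp T_B(af_S)$ by a small matrix over $A$. Let $\mathcal F$ list all the resulting diagonal entries.

**Step 3: averaging.** Suppose that $\mu$ orders $\mathcal F$. Then $\mu(Q_S\otimes Q_S)\approx m_S^2$, where $m_S$ is the sum of the signs $\eta_i$ over the diagonal entries for $Q_S$.

On the other hand, the splitting of $B\otimes B$ gives a small congruence from $Q_S\otimes Q_S$ to

$$\mathop{\perp}_{i,j\in\{0,1\}}\Bigl(T_B(a^{i+j}f_S^2)\perp T_{B'}\bigl(a(\theta)^ia(\theta')^jf_S(\theta)f_S(\theta')\bigr)\Bigr).$$

Remove square factors from the first terms, and apply Lemma 3 to the others. We get

$$m_S^2\approx2\bigl(\mu T_B(1)+\mu T_B(a)\bigr)+\sum_{\varepsilon\in\mathcal C}w_\varepsilon(1+\xi)(1+\xi')\,\tau_S\tau'_S.$$

Average over $S\in\mathcal S$. By Step 1 and (4), the average of the last sum has absolute value at most $4n^2|\mathcal C|b\le\frac12$. Choose $k_0$ so that the error in $\approx$ is at most $\frac12$. Since $m_S^2\ge0$, the lemma follows. ∎

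## 5. Descent to a real point

**Theorem 6.** *Let $F\in R$ be nonnegative on $\mathbb R^d$, of degree at most $D$, where $D\ge2$. Let $(K,x)$ be any point with $F(x)\ne0$. Then $(-F(x))$ is not $k$-consistent for $k\ge(2^dD)^{Cd^4}$.*

### The Euler–Jacobi formula

Call $q_1,\dots,q_m\in K[Y_1,\dots,Y_m]$ a **pure system** if $q_l=Y_l^{e_l}+(\text{terms of lower total degree})$, with $e_l\ge1$. We allow $m=0$. Such a system is a Gröbner basis. Its quotient algebra has the basis $Y^\gamma$, $0\le\gamma_l<e_l$, and reduction to this basis does not raise degrees.

In our applications, $q_l$ also has total degree at most $e_l$ as a real polynomial in $(Y,x)$. In that case, a real polynomial of degree $j$ in $(Y,x)$ reduces to an element with coordinates in $A_j$.

**Lemma 7.** *Suppose the quotient $B$ of such a system, with its monomial basis, is a small algebra. Then the Jacobian determinant $J$ is a unit. We have $\mu T_B(J)\approx0$ if some $e_l$ is even, and $\mu T_B(J)\approx1$ otherwise.*

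*Proof.* Put $\omega=(e_l-1)_l$. Let $\ell:B\to K$ take the coefficient of $Y^\omega$. It kills every monomial of degree at most $|\omega|$ other than $Y^\omega$.

Write $q_l(Y)-q_l(Z)=\sum_ja_{lj}(Y,Z)(Y_j-Z_j)$ using divided differences. Then

$$\Delta(Y,Z):=\det(a_{lj})=\sum_{\gamma\le\omega}Y^\gamma Z^{\omega-\gamma}+(\text{terms of degree}<|\omega|).$$

Thus $\ell(\Delta(\cdot,z))=1$ for every $z$ over $\overline K$. If $y\ne z$ are zeros of the system, then $\Delta(y,z)=0$, while $\Delta(z,z)=J(z)$. Since $B$ is étale, $\Delta(\cdot,z)$ is $J(z)$ times the idempotent at $z$. It follows that $J$ is a unit and $\ell(u)=\operatorname{Tr}(u/J)$. So multiplication by $J$ is a small congruence between $T_B(J)$ and the form $\Phi(u,v)=\ell(uv)$.

From each two-element set $\{\gamma,\omega-\gamma\}$, choose one exponent of degree at most $|\omega|/2$. The chosen monomials span a totally isotropic subspace for $\Phi$. If some $e_l$ is even, this subspace has half dimension. Otherwise, adjoining the vector $(Y^{\omega/2},1)$ gives a totally isotropic subspace of half dimension for $\Phi\perp\langle-1\rangle$. In both cases apply Lemma 2(b). ∎

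### The descent

Let $e_1$ be the least even integer greater than $D$, and put

$$e_l=2^{l-1}e_1,\qquad H=e_1\cdots e_d\le(2^dD)^d.$$

For $0\le i\le d$, an **$(i,k)$-state** consists of a point $(K,x)$ and polynomials $g_l=X_l^{e_l}+(\text{terms of lower degree})\in R$, $l\in[i]$, with the following properties.

* **(S1)** All $g_l(x)=0$. If $i\ge1$, then $g_1>0$ on $\mathbb R^d$.
* **(S2)** The algebra $B=K[Y_1,\dots,Y_i]/\bigl(g_l(Y_1,\dots,Y_i,x_{i+1},\dots,x_d)\bigr)_{l\le i}$ is étale.
* **(S3)** The list $(v(x))$ is $k$-consistent. Here $v=-F$ if $i=0$. If $i\ge1$, then $v=\kappa J_i$ for some sign $\kappa$, where $J_i=\det(\partial g_l/\partial X_j)_{l,j\le i}$.

For $i=0$ we put $J_0=\kappa=1$.

**Proposition 8.** *If an $(i,k)$-state exists, with $i<d$ and $k\ge H^{Cd^2}r$, then an $(i+1,r)$-state exists.*

*Proof.* **Step 1: the next equation.** Put $e=e_{i+1}$, so that $e>\deg v$. Set

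$$g=g_{i+1}=X_{i+1}^e+c-\Lambda v,\qquad 0<c<1.$$

Let $L$ be a witness for (S3). The form $L(v(x)u^2)$ is positive definite on $A_k$. So for a large real $\Lambda>0$ and all $c\in(0,1)$, the form $L(-g(x)u^2)$ is positive definite too. Thus $(-g(x))$ is $k$-consistent. If $i=0$, then $g>0$ on $\mathbb R^d$.

Regard polynomials as elements of $K[Y]=K[Y_1,\dots,Y_{i+1}]$ by substituting $x_{i+2},\dots,x_d$ for the remaining variables. Put

$$\mathcal O=K[Y]/(g_1,\dots,g_i),\qquad z=Y_{i+1}-x_{i+1},\qquad B^+=\mathcal O/(g).$$

Then $B=\mathcal O/(z)$. We claim that $c$ can be chosen so that $g$ is a unit of $B$ and $B^+$ is étale.

The first condition excludes finitely many $c$. For the second, note that $\mathcal O$ is free of finite rank over $K[Y_{i+1}]$. The norm of $J_i$ is a nonzero polynomial, because $J_i$ is a unit in the fibre $B$. So $\operatorname{Spec}\mathcal O$ is a curve that is smooth outside finitely many points. In characteristic zero, the function $X_{i+1}^e-\Lambda v$ has finitely many critical values on the smooth part. Choose $c$ so that $-c$ avoids these values and the values at the singular points. This proves the claim.

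Both $B$ and $B^+$ are now small algebras. Since $g$ and $z$ are comaximal in $\mathcal O$, the element $z$ is a unit of $B^+$, and there is a small isomorphism

$$\mathcal O/(gz)\cong B\times B^+.$$

**Step 2: choosing a signature.** Suppose first that $i\ge1$. A generic real linear form $\theta$ in $Y_1,\dots,Y_i$ generates $B$. By (S1), its characteristic polynomial is $(Z-\theta(x))p(Z)$, with $p\in A[Z]$ monic. This gives a small isomorphism $B\cong K\times B^-$, where $B^-=K[Z]/(p)$.

Let $a$ be the image of $-g$ in $B^-$, multiplied by the square of a common denominator. Then $a$ is a small unit. There is a small congruence

$$T_B(1)\perp T_B(-g)\cong\langle1,-g(x)\rangle\perp T_{B^-}(1)\perp T_{B^-}(a).\tag{5}$$

Let $\mathcal F=(c_j)$ be the list given by Lemma 5 for $B^-$ and $a$. If $i=0$, omit $B^-$ and let $\mathcal F$ be empty.

Put $k'=H^{C_1d}r$, where $C_1$ is a large absolute constant. Apply Corollary 4 with $H$ replaced by $H^{O(d)}$, to allow for the length of $\mathcal F$. Its factor becomes $H^{O(d^2)}$. So if $C$ is large enough, the list consisting of $-g(x)$ and the elements $\eta_jc_j$ is $2k'$-consistent for some signs $\eta_j$.

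Let $\mu$ be the signature of order $k'$ defined by a witness for this list. Then $\mu\langle1,-g(x)\rangle=2$. Also $\mu$ orders $\mathcal F$; for the products $c_j^2$, use $c_jA_{k'}\subseteq A_{2k'}$. From now on, $\approx$ refers to $k'$. By (5) and Lemma 5,

$$\mu T_B(1)+\mu T_B(-g)\ge\tfrac32-H^{O(d)}/k'.\tag{6}$$

**Step 3: inserting the Jacobian.** Apply Lemma 3 to the units $(\kappa J_i,-g)$ of $B$, with admissibility parameter $e\le H$. The pattern $(-1,+1)$ is inadmissible. For $i=0$ this is clear. For $i\ge1$ it follows from the identity

$$\Lambda(-\kappa J_i)+(-g)+x_{i+1}^e+c=0\quad\text{in }B.$$

The other three patterns satisfy $\varepsilon_1(1+\varepsilon_2)=1+\varepsilon_2$. Therefore

$$\kappa\bigl(\mu T_B(J_i)-\mu T_B(gJ_i)\bigr)\approx\mu T_B(1)+\mu T_B(-g).\tag{7}$$

**Step 4: moving along the curve.** The system $(g_1,\dots,g_i,gz)$ is pure. Its Jacobian is $gJ_i+zJ_{i+1}$, which equals $gJ_i$ in $B$ and $zJ_{i+1}$ in $B^+$.

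Lemma 7 gives the same approximate value for this system as for the system defining $B$. That value is $0$ if $i\ge1$, because $e_1$ is even, and it is $1$ if $i=0$. Hence

$$\mu T_B(gJ_i)+\mu T_{B^+}(zJ_{i+1})\approx\mu T_B(J_i).\tag{8}$$

For large $C_1$, relations (6)–(8) give $|\mu T_{B^+}(zJ_{i+1})|\ge1$.

Apply Lemma 3 to the units $(z,J_{i+1})$ of $B^+$, with parameter $r$. For large $C_1$, the error $H^{O(d)}r/k'$ is less than $1$. So some pattern is admissible. Thus, in some field factor $K'$ of $B^+$, one of $\pm J_{i+1}$ is consistent on the image of $B^+_r$.

Let $x'\in K'^d$ be the image of $(Y_1,\dots,Y_{i+1},x_{i+2},\dots,x_d)$. Then (S1) holds for $x'$. The algebra in (S2) is $B^+\otimes_KK'$, which is étale. The image of $B^+_r$ contains every real polynomial of degree at most $r$ in $x'$, which gives (S3). ∎

*Proof of Theorem 6.* The constants in Proposition 8 do not depend on $i$, since degrees are measured afresh at each new point. If $(-F(x))$ is $H^{Cd^3}$-consistent, then $d$ applications of the proposition give a $(d,1)$-state.

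The coordinates of its point are algebraic over $\mathbb R$, because $R/(g_1,\dots,g_d)$ is finite-dimensional. They are not all real, by (S1). So some coordinate satisfies $(x_l-a)^2+b^2=0$ with $a,b\in\mathbb R$ and $b\ne0$. This contradicts $1$-consistency. ∎

## 6. Proof of Theorem B

### Part (a)

Apply Theorem 6 to $K=\mathbb R(X)$ and $x=X$. Relation (1) reads $\sigma_0-F\sigma_1=0$. The relation is nonempty and $F\neq0$, so both sums of squares are nonzero. ∎

### Part (b)

Put $g=\sum g_i^2$ and replace $D$ by $2D$. It suffices to treat the single generator $g\ge0$, which we may assume is nonconstant.

**Step 1: if $g>0$ on $\mathbb R^d$, then $1+\sigma=hg$ with $\sigma\in\Sigma$ and degrees at most $(2^dD)^{O(d^7)}$.**

Let $k\ge\max(D,3)$ be the bound of Theorem 6. At a point $(K,x)$ with $g(x)=0$, the empty list is not $k$-consistent. For otherwise, the same witness would make $(\rho-\sum x_l^2)$ $k$-consistent for large $\rho$. By compactness, $F=\Lambda g-\rho+\sum X_l^2$ is nonnegative for large $\Lambda$. This contradicts Theorem 6.

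Put $\Delta=k^d$ and $c_j=(6\Delta^{d+1})^{j+1}$. We prove the following claim by induction on $j$.

*If $Y\subseteq\{g=0\}\subset\mathbb C^d$ is defined and irreducible over $\mathbb R$, of dimension $j$ and degree at most $k^{d-j}$, then some element of $1+\Sigma$ of degree at most $c_j$ vanishes on $Y$.*

Apply (1) in the function field of $Y$. We obtain $u\in R$ of degree at most $k$ and $\sigma\in\Sigma$ of degree at most $2k$, such that $u^2+\sigma$ vanishes on $Y$ but $u$ does not.

The set $Y\cap\{u=0\}$ is either empty or of pure dimension $j-1\ge0$ and degree at most $k^{d-j+1}\le\Delta$. Multiply the polynomials given by induction for its components over $\mathbb R$. This gives $P\in1+\Sigma$ vanishing on it, with $\deg P\le\Delta c_{j-1}$. In the empty case take $P=1$.

By the theorems of Heintz and Kollár, $P^e=hu$ on $Y$, with $e\le\Delta^d$ and $\deg h\le(1+\deg P)\Delta^d$. Then $P^{2e}+h^2\sigma\in1+\Sigma$ vanishes on $Y$. Its degree is at most $2(1+\Delta c_{j-1})\Delta^d+2k\le c_j$. This proves the claim.

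Multiplying over the components of $\{g=0\}$ gives $P\in1+\Sigma$ that vanishes on this hypersurface. So $g$ divides $P^D\in1+\Sigma$, whose degree is at most $D^2c_{d-1}=k^{O(d^3)}$.

**Step 2: if $\varphi$ has degree at most $D$ and vanishes at the real zeros of $g$, then $\varphi^{2p}+\sigma=hg$, with $p$ and all degrees at most $(2^dD)^{O(d^7)}$.**

We may assume $\varphi\neq0$. Apply Step 1 to $g+(1-Z\varphi)^2$, in $d+1$ variables. Let $p$ bound the degrees in the resulting identity. Substitute $Z=1/\varphi$ and multiply by $\varphi^{2p}$.

**Step 3: the Zariski closure $V\subset\mathbb C^d$ of the real zero set of $g$ has degree at most $\Delta_0=d(D+1)^d$.**

A bound of this kind is due to Roy and Vorobjov [RV]. We include a proof.

Each component $Y$ of $V$ has a smooth real point lying on no other component. Near it, the real zero set of $g$ is a manifold $U_Y$ of dimension $j=\dim Y<d$, which is Zariski dense in $Y$. After a generic real linear change of coordinates and shrinking, each $U_Y$ is a graph over the first $\dim Y$ coordinates.

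Fix $j$. Let $W$ be the Zariski closure of

$$\{(y,t)\in\mathbb C^d\times\mathbb C^\times:\ \partial_lg(y)+ty_l^D=0\text{ for all }l>j\}.$$

This set has finite fibres over $(y_1,\dots,y_j,t)$. So $W\cap\{t=0\}$ has dimension at most $j$ and degree at most $(D+1)^d$.

Suppose $\dim Y=j$. Each point of $U_Y$ is a strict local minimum of $g$ on the slice with the first $j$ coordinates fixed. It is therefore a limit, as $t\to0$, of local minima of $g+t\sum_{l>j}y_l^{D+1}/(D+1)$ on that slice. Hence $Y$ is a component of $W\cap\{t=0\}$. Summing over $j$ gives the bound.

**Step 4: conclusion.** If $V$ is empty, multiply the identity of Step 1 by $f^2$. Otherwise, let $V$ be the zero set of $u_1,\dots,u_b\in R$, of degree at most $\Delta_0$. Put $\varphi=\sum u_l^2$. Step 2, with $2\Delta_0$ in place of $D$, gives

$$\varphi^{2p}+\sigma=hg,$$

where $p$ and all degrees are at most $D^{O(d^8)}$.

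The given $f$ vanishes on $V$. By Kollár's theorem, $f^e=\sum h_lu_l$ with $e\le\Delta_0^d$ and $\deg h_l\le(1+\deg f)\Delta_0^d$. Put $\psi=\sum h_l^2$. Lagrange's identity gives $\psi\varphi\in f^{2e}+\Sigma$. Therefore

$$\psi^{2p}hg=(\psi\varphi)^{2p}+\psi^{2p}\sigma\in f^{4ep}+\Sigma.$$

This identity satisfies the stated bounds. ∎

### Part (c)

Apply (b) to the polynomials $g_i$ and $W_j^2-a_j$ in $d+s$ variables. Pass to $R[W]/(W_j^2-a_j)$, which is free over $R$ with basis $(W_S)$, and take the coefficient of $1$. For a square $(\sum_Su_SW_S)^2$, this coefficient is $\sum_Su_S^2a_S$. Degrees grow by a factor of at most $D$. ∎

## 7. Proof of Theorem A

**(2) implies (1).** Let $G(a)v=0$, and suppose that $f_{j+1}(a)v=0$. Then $(|f_j(a)|^{2q}+\sigma_j(a))\,f_j(a)v=0$. Either $f_j(a)=0$ or the scalar factor is positive, so $f_j(a)v=0$. Descending induction from $f_n=0$ gives $f(a)v=0$.

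**(1) implies (2).** Put $Q=G^TG$ and write $\det(ZI+Q)=\sum_jc_jZ^{n-j}$. Define

$$P_j=\sum_{l=0}^j(-1)^lc_{j-l}Q^l,\qquad f_j=fP_j.$$

Then $f_0=f$, and $f_n=0$ by the Cayley–Hamilton theorem. Also, $f_j-c_jf$ is a polynomial row times $G$. Hence

$$c_{j+1}f_j=c_jf_{j+1}+w_j'G,\qquad\deg w_j'\le\deg f+4nD.\tag{9}$$

Let $a\in\mathbb R^d$ satisfy $c_{j+1}(a)=0$. Since $Q(a)$ is positive semidefinite, its rank is at most $j$. On an eigenvector of $Q(a)$, the matrix $P_j(a)$ acts by the $j$-th elementary symmetric function of the other $n-1$ eigenvalues. If the eigenvalue is nonzero, then at most $j-1$ of the others are nonzero, so this function vanishes. Thus $P_j(a)$ maps into $\ker Q(a)=\ker G(a)$. By (1), $f_j(a)=0$.

Apply Theorem B(b) to $|f_j|^2$ and the generator $c_{j+1}$, which has degree at most $2nD$. The bound on the exponent does not depend on $f$. After multiplying by an even power of $|f_j|^2$, we obtain

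$$|f_j|^{2q}+\sigma_j=h_j'c_{j+1}.$$

Here $q\ge2$ is a power of two that depends only on $n,d,D$, and $q\le(2nD)^{O(d^8)}$. Multiply by $f_j$ and use (9). This gives (2), with $h_j=h_j'c_j$ and $w_j=h_j'w_j'$.

**The number of iterations.** Write $q=2^b$. Suppose that a submodule $N'$ contains $(|u|^{2q}+\sigma)u$, where $u=(u_1,\dots,u_n)\in M$ and $\sigma\in\Sigma$. Tensoring with $u$ shows that $|u|^qu\in\alpha(N')$. Repeating this with $\sigma=0$ gives $|u|^2u\in\alpha^b(N')$.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $M$. The identities

$$\sum_iu_iu\otimes u_iu=|u|^2u\otimes u,\qquad u\otimes u=\sum_i\mathbf e_i\otimes u_iu$$

give first $u_iu\in\alpha^{b+1}(N')$ and then $u\in\alpha^{b+2}(N')$.

Apply this successively to $u=f_{n-1},\dots,f_0$. We get $\sqrt[\mathcal E]{N}\subseteq\alpha^{n(b+2)}(N)$. The reverse inclusion follows by evaluating the relations that define $\alpha$ at pairs $(a,v)$ with $G(a)v=0$. ∎
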